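\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\BZ}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
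\newcommand{\sM}{\mathsf M}
\newcommand{\sC}{\mathsf C}
\newcommand{\na}{\mathsf a}
\newcommand{\nb}{\mathsf b}
\newcommand{\nc}{\mathsf c}
\newcommand{\nf}{\mathsf f}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title{Nonlinear modulational stability of convection rolls\\
between stress-free plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{\bf MR Subject Classification}: 35B35, 35B10, 76E06, 76E30.
\end{center}

\begin{abstract}
We study straight convection rolls of the three-dimensional Boussinesq
equations in an infinite layer with stress-free boundaries. Galilean
invariance couples the phase of the rolls to a weakly damped horizontal flow,
so that the linearization has a Jordan block at the origin of its essential
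spectrum. We show that diffusive spectral stability and a hyperbolicity
condition imply nonlinear asymptotic stability, up to a phase modulation,
under small perturbations of finite energy. The modulation may be unbounded.
For localized perturbations we obtain algebraic decay and uniform convergence
to the original roll. We then verify the hypotheses near onset, by hand, for
every Prandtl number above the Zippelius--Siggia value $0.782\ldots$ and
throughout the wedge of wavenumbers predicted by Busse and Bolton. Both
restrictions are sharp. Thus Rayleigh's original model of convection has
nonlinearly stable rolls in the unbounded layer.
\end{abstract}

\tableofcontents

\section{Introduction}

A fluid layer heated from below starts to convect in a periodic array of
parallel rolls. This is a basic example of pattern formation, and one would
like to know whether the pattern persists in a wide layer, where it is free to
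bend and stretch over long distances. We consider the question in the setting
chosen by Rayleigh \cite{Ra}, that of the Boussinesq equations
\begin{equation}\label{e:B}
\begin{aligned}
\p_tu+u\cdot\nabla u+\nabla p&=P(\Delta u+R\theta\e_3),\qquad \dv u=0,\\
\p_t\theta+u\cdot\nabla\theta&=\Delta\theta+Ru_3,
\end{aligned}
\end{equation}
for $(x,z)\in\R^2\times(0,\pi)$, with \emph{stress-free} boundary conditions
\begin{equation}\label{e:bc}
\p_zu_1=\p_zu_2=u_3=\theta=0\qquad\text{at }z=0,\pi.
\end{equation}
Here $\theta$ is the deviation from the conductive temperature, $P>0$ is the
Prandtl number, and $\pi^4R^2$ is the Rayleigh number. Convection begins at
$R_c^2=27/4$ with wavenumber $k_c=1/\sqrt2$.

Although the neutral modes are explicit, the stability of the resulting rolls
is delicate. The plates exert no tangential force, so horizontal momentum is
conserved and a large-scale horizontal flow decays very slowly. This changes
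the classical picture of Schl\"uter, Lortz and Busse \cite{SLB}. Using
amplitude equations, Zippelius and Siggia \cite{ZS} found no stable rolls near
onset for $P<0.782$. Busse and Bolton \cite{BB} found that the monotone and
oscillatory skewed-varicose instabilities leave only a thin wedge of
wavenumbers, which is nonempty for $P>0.543$; see also Bernoff \cite{Be}.
Mielke \cite{M} proved sideband instability rigorously in various parameter
domains, and Kagei and von Wahl \cite{KW} justified the Eckhaus criterion for
two-dimensional disturbances. The most complete linear study is that of
Podvigina \cite{Po}, who mapped the region of stability to doubly periodic
disturbances without prescribing a scaling among the small parameters.
To our knowledge it has remained open whether any of these rolls is
\emph{nonlinearly} stable in the unbounded three-dimensional layer.

For other periodic patterns there are two lines of nonlinear theory. The first
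goes back to Schneider's work on the Swift--Hohenberg equation and Taylor
vortices \cite{S1,S2}, extended by Uecker \cite{U} to Swift--Hohenberg rolls in
the plane. There the only neutral mode is a diffusing phase. The second treats
parabolic conservation laws \cite{OZ,JZ,JNRZ}. In particular, Barker, Johnson,
Noble, Rodrigues and Zumbrun \cite{BJNRZ} proved that spectral stability
implies nonlinear modulational stability for the generalized
Kuramoto--Sivashinsky equation, where Galilean invariance produces a Jordan
block above the translation mode. Melinand and Rodrigues \cite{MR} treat
doubly periodic waves of reaction--diffusion--advection systems with
nonlocalized phases, in the absence of conservation laws.

We prove here that \emph{rolls in the Busse--Bolton wedge are nonlinearly
stable near onset for every $P>0.782\ldots$}, and we give a general criterion
that applies at any amplitude. We take the central idea from \cite{BJNRZ} and
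its predecessor \cite{JZ}. One rescales the phase by the Bloch frequency to
unfold the Jordan block, and removes the resulting singular part of the
solution by an implicit change of variables. Only derivatives of the phase
then enter the nonlinearity, and the conservation law compensates for the
remaining loss.

Three features of \eqref{e:B} require further arguments. First,
incompressibility makes the Bloch operators discontinuous at the origin, and
the change of variables has to accommodate both the divergence constraint and
a nonlocal pressure. We use polar coordinates in frequency and the Piola
transform. Second, the two modulation speeds coincide for wave vectors
perpendicular to the roll axes, so the strict hyperbolicity assumed in
\cite{BJNRZ,JZ} always fails. We replace diagonalization by a bound that is
uniform across the crossing. Third, quadratic terms are critical for data of
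finite energy. We close the iteration in the space-time $L^4$ norm familiar
from two-dimensional Navier--Stokes theory \cite{La}.

The stability boundaries themselves are not new, and the reduction to three
critical modes by which we reach them is in the tradition of \cite{BB,M,Po}.
The nonlinear argument, however, needs a quadratic bound on the spectrum that
is uniform over all Bloch frequencies, and we give a complete proof of it.

The rest of this section states the assumptions and results.
Section~\ref{s:onset} verifies the assumptions near onset, and
Section~\ref{s:proof} proves that they imply nonlinear stability.

\subsection{Equations and assumptions}

Write $U=(u,\theta)$ and $u_h=(u_1,u_2)$. We extend $u_h$ and $p$ evenly, and
$u_3$ and $\theta$ oddly, to functions of $z\in\T=\R/2\pi\Z$. All unknowns are
understood to have these parities, and Sobolev norms are taken on
$\R^2\times\T$. For $H^2$ fields this is equivalent to imposing \eqref{e:bc}.
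Identifying vectors in $\R^2$ or $\R^3$ with vectors in $\R^4$ by appending
zeros, we write \eqref{e:B} as
\[
\p_tU+B(U,U)+\nabla p=\cD\Delta U+\cK U,\qquad \dv u=0,
\]
where $B(U,V)=(u\cdot\nabla)V$, $\cD=\diag(P,P,P,1)$ and
$\cK U=R\,(0,0,P\theta,u_3)$.

\subsubsection{Rolls}

A \emph{roll} of wavenumber $k$ is a smooth nonzero steady solution
$(\bar U,\bar p)$ that is independent of $x_2$ and $2\pi/k$-periodic in $x_1$,
with $\bar u_2=0$, with $\bar u_1$ odd in $x_1$, and with
$\bar u_3,\bar\theta,\bar p$ even in $x_1$. We denote the average over a period
cell in $(x_1,z)$ by $\langle\cdot\rangle$ and put
\[
E=\langle\bar u_1^2\rangle>0.
\]
For $k$ near $k_c$ there is a classical branch of small rolls \cite{MV,SLB},
recalled in Section~\ref{s:small}, with
\begin{equation}\label{e:branch}
\bar u_3=2\eps\cos kx_1\sin z+O(\eps^3),\qquad
R^2=\frac{(1+k^2)^3}{k^2}+\frac{(1+k^2)^2}{2k^2}\,\eps^2+O(\eps^4).
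\end{equation}

\subsubsection{Linearized equations and the Bloch transform}

The linearization about a roll is $\p_tW=\PP\cA W$, where $\PP$ is the Leray
projector, acting on the velocity, and
\[
\cA W=\cD\Delta W+\cK W-B(\bar U,W)-B(W,\bar U).
\]
With $\BZ=[-k/2,k/2]\times\R$, the Bloch representation is
\[
W(x,z)=\int_{\BZ}e^{i\xi\cdot x}\check W(\xi;x_1,z)\,d\xi,\qquad
\check W(\xi)=\sum_{n\in\Z}e^{inkx_1}\hat W(\xi+nk\e_1,z),
\]
where the hat is the horizontal Fourier transform. Up to a constant factor it
is an $L^2$ isometry. A subscript $\xi$ on a differential operator denotes
conjugation by $e^{i\xi\cdot x}$.

Set $\xi=r\omega$ with $|\omega|=1$, and $\omega^\perp=(\omega_2,-\omega_1)$.
On the nonconstant Fourier modes of the cell, $\PP$ is analytic in $\xi$. On
the constant mode, which by parity is a horizontal velocity, it equals
$\omega^\perp\otimes\omega^\perp$. Hence $\PP$ is analytic in $(r,\omega)$,
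including at $r=0$ and for small negative $r$. In order to work on a fixed
space, we define on $L^2$ of the cell, with domain $H^2$,
\[
L(r,\omega)=\PP\cA_\xi\PP+(1-\PP)(P\Delta_\xi-1).
\]
The second term only adds spectrum in $(-\infty,-1]$. These operators form an
analytic family with compact resolvent. They are first-order perturbations of
$\cD\Delta_\xi$, hence uniformly sectorial, and their numerical ranges lie in
$\{\Re\lambda\le C-c|\xi|^2\}$. For $\xi\neq0$ we also write $L_\xi$.

\subsubsection{Spectral stability assumptions}

Translation and Galilean invariance give
\begin{equation}\label{e:chain}
L(0,\omega)v_1=0,\qquad L(0,\omega)v_2=-\omega_2v_1,\qquad
v_1=\p_1\bar U,\quad v_2=\omega^\perp.
\end{equation}
We call the roll \emph{diffusively spectrally stable} if the following hold.
\begin{itemize}
\item[(D1)] There is $c_0>0$ with
$\spec L_\xi\subset\{\Re\lambda\le-c_0|\xi|^2\}$ for all
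$\xi\in\BZ\setminus\{0\}$.
\item[(D2)] For every $\omega$, the only spectrum of $L(0,\omega)$ in
$\{\Re\lambda\ge0\}$ is the eigenvalue $0$, with algebraic multiplicity two.
\end{itemize}
Let $\cR$ be the half-turn $x\mapsto-x$, $u_h\mapsto-u_h$. It fixes $\bar U$,
and
\begin{equation}\label{e:turn}
\cR L(r,\omega)\cR=L(-r,\omega),\qquad \cR v_j=-v_j.
\end{equation}
Under (D2) the linearization is therefore invertible on fields with the
symmetries of a roll. By the implicit function theorem, $\bar U$ belongs to a
smooth family $\tilde U(kx_1,z;k)$ of rolls with the same $R$ and $P$, and
$E$ becomes a function of $k$. Our last assumption is
\begin{itemize}
\item[(H)] $kE'(k)>E(k)$.
\end{itemize}
Equivalently,
$\Gamma(\omega):=(kE'-E)\,\omega_1^2+E\,\omega_2^2$ is positive for every
$\omega$.

\begin{remark}
Formally, the phase of a modulated roll is transported by the mean flow, which
is in turn driven by the Reynolds stress $E(|K|)K\otimes K/|K|^2$ of the local
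wave vector $K$; compare \cite{CF}. This Whitham system has characteristic
speeds $\pm\omega_2\sqrt{\Gamma(\omega)}$. Thus (H) expresses hyperbolicity,
and the speeds cross at $\omega_2=0$.
\end{remark}

\subsection{Main results}

To a phase $\psi(x,t)$ we associate the map
$\Phi(t):(x,z)\mapsto(x_1-\psi(x,t),x_2,z)$. Likewise $\Phi_0$ is associated
with $\psi_0$.

\begin{theorem}\label{t:main}
Let $\bar U$ be a roll satisfying {\rm(D1)}, {\rm(D2)} and {\rm(H)}. There are
$\delta_*,C>0$ with the following property. Suppose that $\dv u_0=0$ and that,
for some $\psi_0:\R^2\to\R$,
\[
\delta_0:=\|U_0\circ\Phi_0-\bar U\|_{H^2}+\|\nabla\psi_0\|_{H^4}\le\delta_*.
\]
Then \eqref{e:B}--\eqref{e:bc} has a global strong solution with $U(0)=U_0$,
and there is a phase $\psi$ with $\psi(0)=\psi_0$ such that
\begin{equation}\label{e:stab}
\|U(t)\circ\Phi(t)-\bar U\|_{H^2}+\|\nabla\psi(t)\|_{H^4}\le C\delta_0
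\qquad(t\ge0).
\end{equation}
The left side of \eqref{e:stab} tends to zero as $t\to\infty$. If moreover
$\psi_0=0$ and
\[
\delta_1:=\delta_0+\Big\|\int_0^\pi(u_{0,h}-\bar u_h)\,dz\Big\|_{L^1(\R^2)}
\le\delta_*,
\]
then for $t\ge0$ and $2\le q\le\infty$,
\begin{align}
\|U(t)\circ\Phi(t)-\bar U\|_{L^q}+\|\nabla\psi(t)\|_{L^q}
&\le C\delta_1(1+t)^{-(1-1/q)},\label{e:rate1}\\
\|U(t)-\bar U\|_{L^\infty}+\|\psi(t)\|_{L^\infty}
&\le C\delta_1(1+t)^{-1/2}.\label{e:rate2}
\end{align}
\end{theorem}

The solution is unique among those differing from it by an element of
$H^1(0,T;L^2)\cap L^2(0,T;H^2)$ for every $T$. When $\psi_0=0$, the
perturbation $U-\bar U$ lies in this class, so $U$ is the usual strong
solution. In general $\psi_0$ may be unbounded.

For the small rolls \eqref{e:branch} we measure the wavenumber by a parameter
$h$, through
\begin{equation}\label{e:h}
k^2=\frac12-\frac{h\eps^2}{24},\qquad\text{so that}\qquad
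h=54\,\frac{k_c^2-k^2}{R^2-R_c^2}+O(\eps^2).
\end{equation}
Let $P_*=0.782\ldots$ be the positive root of $P^2=(6-4\sqrt2)(1+P)$, and put
\[
\kappa=\frac P{1+P},\qquad
h_*(P)=6-4\kappa+\frac32\kappa^2\big(\sqrt{1+P}+\sqrt{5+P}\,\big)^2.
\]
For $P\ge3/4$ we have $\kappa\ge3/7$ and
$h_*(P)-7\ge18\kappa^2-4\kappa-1>0$.

\begin{theorem}\label{t:onset}
Fix $P>0$ and $h\in\R$, and consider the rolls \eqref{e:branch}, \eqref{e:h}
with $\eps>0$ sufficiently small.
\begin{itemize}
\item[(i)] If $P>P_*$ and $7<h<h_*(P)$, then {\rm(D1)}, {\rm(D2)} and {\rm(H)}
hold. The smallness condition on $\eps$ is uniform for $h$ in compact
subintervals.
\item[(ii)] If $P<P_*$, or $h<7$, or $h>h_*(P)$, then some $L_\xi$ has an
eigenvalue with positive real part.
\end{itemize}
\end{theorem}

\begin{corollary}
For every $P>P_*$ and every $R>R_c$ close enough to $R_c$, there is an open
interval of wavenumbers whose rolls satisfy all the conclusions of
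Theorem~\ref{t:main}.
\end{corollary}

Part (ii) recovers the instabilities discussed above and is included to show
that (i) is sharp. We do not treat the borderline values of $P$ and $h$, and
the constants of Theorem~\ref{t:main} depend on the roll.

\section{Spectral stability near onset}\label{s:onset}

\subsection{Momentum balance and neighboring rolls}

We begin with two identities valid at any amplitude. For a field $q$ on the
cell, with velocity $u$, put
\[
\ell(q)=\omega^\perp\cdot\langle u_h\rangle,\qquad
\cS(q)=\langle\bar u_h\otimes u_h+u_h\otimes\bar u_h\rangle.
\]
If $q=\PP q$, the horizontal momentum equation is in divergence form, and
averaging it gives
\begin{equation}\label{e:mom}
\langle(\cA_\xi q)_h\rangle=-Pr^2\langle u_h\rangle-ir\,\cS(q)\omega.
\end{equation}
In particular $\ell\circ L(0,\omega)=0$. Note also that $\cS(v_1)=0$.

\begin{lemma}\label{l:Z}
Suppose that $\bar U$ belongs to a smooth family $\tilde U(kx_1,z;k)$ of rolls
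with $R$ fixed. Let $Z=\omega_1k\,\p_k\tilde U+\omega_2\bar u_1\e_2$, where
$\p_k$ acts on the last argument. Then $\cR Z=Z$ and
\[
L(r,\omega)(v_1+irZ)=O(r^2),\qquad
\omega^\perp\cdot\cS(Z)\omega=\omega_2\Gamma(\omega).
\]
\end{lemma}

\begin{proof}
The rotated rolls with wave vectors $k(\e_1+\tau\omega)$ are steady solutions.
Their derivative at $\tau=0$ is $(\omega\cdot x)v_1+Z$. This field is therefore
divergence free, and $\cA$ maps it to the gradient of
$(\omega\cdot x)\p_1\bar p+p_Z$ for some periodic $p_Z$. Also
$\cA v_1=\nabla\p_1\bar p$. Locally in $x$, with all derivatives,
\[
e^{i\xi\cdot x}(v_1+irZ)=v_1+ir\big((\omega\cdot x)v_1+Z\big)+O(r^2).
\]
Hence both $\dv_\xi(v_1+irZ)$ and
$\cA_\xi(v_1+irZ)-\nabla_\xi(\p_1\bar p+irp_Z)$ are $O(r^2)$. Since $v_1+irZ$
has zero average, the first fact gives $(1-\PP)(v_1+irZ)=O(r^2)$. The second
then gives the bound on $L(v_1+irZ)$. The last identity follows from
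\[
\cS(Z)=\begin{pmatrix}\omega_1kE'&\omega_2E\\ \omega_2E&0\end{pmatrix}.
\qedhere
\]
\end{proof}

\subsection{The small rolls}\label{s:small}

Let $L^\flat$ be the operator $L$ with $\bar U$ replaced by $0$, keeping $k$
and $R$. It is self-adjoint for the inner product
$(U,U')=\langle P^{-1}u\cdot\overline{u'}+\theta\,\overline{\theta'}\rangle$
and preserves Fourier modes. Consider a horizontal wave vector $K$, with
$s=|K|^2$, and a vertical wavenumber $m$. Solenoidal fields with
$u_3=\theta=0$ decay at the rate $P(s+m^2)$. The remaining solenoidal modes
have $m\ge1$ and decay exactly when $R^2s<(s+m^2)^3$. At $R=R_c$ the only
neutral modes thus have $(s,m)=(0,0)$ or $(s,m)=(\frac12,1)$.

For $m=1$ and $b=1+s$, the leading eigenvalue $\lambda(s)$ solves
$(\lambda+Pb)(\lambda+b)=PR^2s/b$, so
\begin{equation}\label{e:lam}
\lambda(s)=\kappa\,\frac{R^2s-b^3}{b^2}+O(\lambda^2).
\end{equation}
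The eigenfunction and its squared norm are
\[
\varphi_K=\Big(\frac{iK}s\cos z,\ \sin z,\ \Theta\sin z\Big)e^{iK\cdot x},
\qquad \Theta=\frac R{b+\lambda},\qquad
N(s)=\frac12\Big(\frac b{Ps}+\Theta^2\Big).
\]
At onset $N=3/(2\kappa)$ and $N'/N=-4/3$. If $|K|=|K'|$ and the two vectors
make an angle $\alpha$, direct multiplication gives
\begin{equation}\label{e:quad}
\begin{aligned}
Q_{K,K'}&:=\PP\big(B(\varphi_K,\varphi_{K'})+B(\varphi_{K'},\varphi_K)\big)\\
&=(1-\cos\alpha)\,\PP\Big[\Big(\frac{i(K+K')}{2s}\cos2z,\ \sin2z,\
\Theta\sin2z\Big)e^{i(K+K')\cdot x}\Big],
\end{aligned}
\end{equation}
the $z$-independent part of the product being a gradient.

In the class of fields with the symmetries of a roll, the neutral space is
spanned by $U_1=\varphi_{k\e_1}+\varphi_{-k\e_1}$. Bifurcation from a simple
eigenvalue gives a branch, analytic in $(\eps,k)$ after rescaling $x_1$,
\begin{equation}\label{e:roll}
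\bar U=\eps U_1+\eps^2U_2+O(\eps^3),\qquad
U_2=\big(0,0,0,-\tfrac12\Theta\sin2z\big).
\end{equation}
Here $2\eps$ is the coefficient of $\cos kx_1\sin z$ in $\bar u_3$, and $U_2$
is read off from \eqref{e:quad}. On the neutral curve $\Theta^2=b/s$, so
\begin{equation}\label{e:landau}
\big(B(\varphi_K,U_2),\varphi_K\big)/N=\Theta^2/(4N)=\kappa/2\qquad(|K|=k).
\end{equation}
The solvability condition is thus $\lambda(k^2)=\kappa\eps^2/2+O(\eps^4)$,
which by \eqref{e:lam} is \eqref{e:branch}. By the exchange of stability
formula for a pitchfork \cite{CR}, the small eigenvalue of the roll within this
symmetry class is $-2\lambda(k^2)+O(\eps^4)=-\kappa\eps^2+O(\eps^4)$.

By local uniqueness, both the shift $x_1\mapsto x_1+\pi/k$ and the reflection
$z\mapsto\pi-z$, $(u_3,\theta)\mapsto-(u_3,\theta)$ change $\eps$ into
$-\eps$. Their composition $\mathcal J$ fixes the roll.

For the rest of this section we impose \eqref{e:h}, with $h$ in a compact set.
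Then $R^2=R_c^2+\frac94\eps^2+O(\eps^4)$. Differentiating \eqref{e:branch} at
fixed $R$, and using $E=\eps^2k^{-2}(1+O(\eps^2))$, we find
\begin{equation}\label{e:chi}
\frac{k\,\p_k\eps}\eps=\chi+O(\eps^2),\qquad
\frac{kE'}E-1=\gamma+O(\eps^2),\qquad
\chi:=\frac{h+2}6,\quad\gamma:=2\chi-3=\frac{h-7}3.
\end{equation}

\subsection{High- and mid-frequency analysis}

The positivity argument in the next proof is that of \cite{SLB}.

\begin{proposition}\label{p:mid}
Let $r_1>0$. If $\eps>0$ is small enough, then
$\spec L_\xi\subset\{\Re\lambda<0\}$ for all $\xi\in\BZ$ with $|\xi|\ge r_1$.
\end{proposition}

\begin{proof}
Large $|\xi|$ are covered by the numerical range. By compactness it suffices to
treat $(\xi,\eps)$ near $(\xi_*,0)$ for each $\xi_*\ne0$ in the limiting zone.
At that point $L=L^\flat\le0$, and the kernel is spanned by the $\varphi_K$
with $K=\xi_*+nk_c\e_1$ and $|K|=k_c$.

The involution $\mathcal J$, acting on functions on the cell, commutes with $L$
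and multiplies such a mode by $(-1)^{n+1}$. Two modes with the same parity of
$n$ would have wave vectors at distance at least $2k_c$. This forces
$K=\pm k_c\e_1$ and $\xi_*=0$. On each eigenspace of $\mathcal J$ there is
therefore at most one eigenvalue near zero, and it is simple. Its first-order
correction vanishes because $U_1$ shifts $n$ by one. By second-order
perturbation theory \cite{K} and \eqref{e:landau}, it equals
\begin{equation}\label{e:second}
\lambda(|\xi+nk\e_1|^2)
+\eps^2\Big(-\frac\kappa2+\frac1N\sum_{K'=\pm k_c\e_1}I_{K'}+o(1)\Big)
\end{equation}
as $(\xi,\eps)\to(\xi_*,0)$, where
\[
I_{K'}=\big(B(\varphi_{-K'},G)+B(G,\varphi_{-K'}),\varphi_K\big),\qquad
G=(-L^\flat)^{-1}Q_{K,K'}.
\]
By \eqref{e:quad}, $Q_{K,K'}$ is nonzero and has vertical wavenumber two, where
$L^\flat$ is negative definite.

The form $\mathfrak b(U,V,W)=(B(U,V),\overline W)$ is trilinear and
antisymmetric in $V,W$. It is invariant under the horizontal reflection
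exchanging $K$ and $K'$, and this reflection fixes $G$. Consequently
$\mathfrak b(G,\varphi_{-K'},\varphi_{-K})=0$ and
\[
I_{K'}=-\mathfrak b(\varphi_{-K'},\varphi_{-K},G)=-\tfrac12(G,Q_{K,K'})<0.
\]
Finally, \eqref{e:lam} gives $\lambda(s)\le\kappa\eps^2/2+O(\eps^4)$ for all
$s$ near $\frac12$. Hence \eqref{e:second} has negative real part.
\end{proof}

\subsection{Low-frequency analysis: reduction to three modes}

For small $r$ and $\eps$, the operator $L^\flat$ has three small eigenvalues,
and the rest of its spectrum stays uniformly in the left half-plane. The
eigenfunctions are $v_2$ and
$\varphi_\pm=e^{-i\xi\cdot x}\varphi_{\xi\pm k\e_1}$, with eigenvalues $-Pr^2$
and $\lambda(k^2+\sigma_\pm)$, where
\[
\sigma_\pm=r^2\pm X,\qquad X=2k\xi_1.
\]
Define $S$ and $T$ by $S\pm T=\lambda(k^2)-\lambda(k^2+\sigma_\pm)$, and put
\[
\Sigma=\sigma_+^2+\sigma_-^2=4\xi_1^2+2r^4+O(\eps^2\xi_1^2),\qquad
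Y=-2\sigma_+\sigma_-=\Sigma-4r^4.
\]
Thus $|Y|\le\Sigma$. From now on $o(1)$ stands for $O(r+\eps)$, uniformly in
$\omega$ and with no relation assumed between $r$ and $\eps$. By \eqref{e:lam},
\[
\lambda(k^2)-\lambda(k^2+\sigma)
=\kappa\sigma\big(2\sigma-\tfrac{20}9\sigma^2+\sigma^3f_1(\sigma)
+\eps^2f_2(\sigma,\eps)\big)
\]
with $f_1,f_2$ analytic. Taking the sum, difference and product at
$\sigma=\sigma_\pm$, we obtain
\begin{equation}\label{e:ST}
\begin{gathered}
S=\kappa\Sigma(1+o(1))+O(\eps^2r^2),\qquad
kT=\kappa\xi_1\big(4r^2-\tfrac{40}9\xi_1^2+O(r^4+\eps^2)\big),\\
S^2-T^2=\kappa^2Y^2+o(1)(Y^2+\eps^2\Sigma).
\end{gathered}
\end{equation}

Let $\Pi^\flat$ be the orthogonal projector onto the three eigenfunctions. It
maps the spectral subspace of $L$ for its three small eigenvalues
isomorphically onto their span. On that subspace we use the coordinates
$(A,\Psi,\zeta)$ given by
\[
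\Pi^\flat q=c_+\varphi_++c_-\varphi_-+\zeta v_2,\qquad
c_\pm=i(A\pm k\Psi),\qquad\zeta=\ell(q).
\]
In these coordinates $L$ is a $3\times3$ matrix $\sM$, analytic in
$(r,\omega,\eps)$.

\begin{lemma}\label{l:matrix}
The matrix $\sM$ is real. With $\eta=\eps^2+r^2$ and
$\beta=\frac23(2-\kappa)$,
\begin{align*}
\sM_{11}&=-S-\kappa\eps^2(1+O(\eta)),&
\sM_{22}&=-S+O(\eps^2r^2),\\
\sM_{12}&=-kT+O(\eps^2|\xi_1|),&
\sM_{21}&=-T/k+O(\eps^2|\xi_1|),\\
\sM_{13}&=-\eps\xi_1\omega_2(\beta+O(\eta)),&
\sM_{31}&=\eps\xi_1\omega_2(4+O(\eta)),\\
\sM_{23}&=-\eps\omega_2(1+O(\eta)),&
\sM_{32}&=\eps r^2\omega_2(2-8\omega_1^2+O(\eta)),
\end{align*}
and $\sM_{33}=-Pr^2(1+O(\eta))$. Moreover
\begin{equation}\label{e:M12}
\sM_{12}=\kappa\xi_1\big(\chi\eps^2-4r^2+\tfrac{40}9\xi_1^2+O(\eta^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{(i) Symmetries.} The composition of $\cR$ with complex conjugation
commutes with $L$ and $L^\flat$ and sends each of $i\varphi_\pm$, $v_2$ to its
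negative. Hence $\sM$ is real. The half-period shift, the half-turn and the two
horizontal reflections act as follows:
\[
\begin{array}{c|cccc}
\text{parameters}&\eps\to-\eps&r\to-r&\omega_1\to-\omega_1&\omega_2\to-\omega_2\\
\hline
\text{signs of }(A,\Psi,\zeta)&(-,-,+)&(+,-,-)&(+,-,-)&(+,+,-)
\end{array}
\]
It follows that $\sM_{12},\sM_{21}$ are divisible by $\xi_1$, that
$\sM_{13},\sM_{31}$ are divisible by $\eps\xi_1\omega_2$, and that
$\sM_{23},\sM_{32}$ are divisible by $\eps\omega_2$. The quotients and the
diagonal entries are analytic, and even in each of $r$ and $\eps$.

\emph{(ii) The values at $r=0$ and at $\eps=0$.} At $r=0$ the null vector $v_1$
has coordinates $(0,\eps+O(\eps^3),0)$, so the second column vanishes. The
third row vanishes by \eqref{e:mom}. Thus $\sM_{32}$ has a further factor
$r^2$, and $\sM_{11}|_{r=0}$ is the pitchfork eigenvalue
$-\kappa\eps^2+O(\eps^4)$. At $\eps=0$ we have $L=L^\flat$, so
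$\sM_{11}=\sM_{22}=-S$, $\sM_{12}=-kT$, $\sM_{21}=-T/k$ and $\sM_{33}=-Pr^2$.
Together with (i), this gives the estimates stated for these five entries,
apart from \eqref{e:M12}.

\emph{(iii) Coupling to the mean flow.} For the other four entries it suffices
to compute $\p_\eps\sM$ at $\eps=0$. This is the compression by $\Pi^\flat$ of
$q\mapsto-B(U_1,q)-B(q,U_1)$, with $k=k_c$. Write $s_\pm=k^2+\sigma_\pm$, and
let $\varphi_\pm^0$ be $\varphi_\pm$ at $r=0$. The contribution of $\zeta$ to
the equation for $c_\pm$ is
\[
\mp\frac{ik\omega_2\zeta}{N(s_\pm)}
\Big((\varphi_\pm^0,\varphi_\pm)\pm\frac{\xi_1}{2Pks_\pm}\Big)
=\mp ik\omega_2\zeta\,\big(1\pm\beta X+O(r^2)\big).
\]
Here we used $(\varphi_\pm^0,\varphi_\pm)=N(s_\pm)\mp\frac12N'X+O(r^2)$ and
$-N'/(2N)+1/(PN)=\beta$. Since $kX=\xi_1$, this gives $\sM_{13}$ and
$\sM_{23}$. By \eqref{e:mom}, the contribution of $c_\pm$ to the equation for
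$\zeta$ is
\[
-\frac{i\omega_2}{2k}\Big(\frac{\sigma_+}{s_+}c_+-\frac{\sigma_-}{s_-}c_-\Big),
\qquad\text{where}\quad
\frac{\sigma_\pm}{s_\pm}=\pm2X+2r^2-4X^2+O(r^3).
\]
This gives $\sM_{31}$ and $\sM_{32}$.

\emph{(iv) Proof of \eqref{e:M12}.} By \eqref{e:roll} and \eqref{e:chi},
\[
\Pi^\flat(v_1+irZ)=ik\eps(\varphi_+-\varphi_-)
+i\eps\chi\xi_1(\varphi_++\varphi_-)+O(\eps^3)+r\,O(\eps^3)+O(r^2),
\]
where the first two remainders denote Taylor terms of order zero and one in
$r$. In view of (ii), the coordinates of this vector are
\[
A=\eps r(\chi\omega_1+O(\eps^2))+O(r^2),\qquad
\Psi=\eps+O(\eps^3)+O(r),\qquad\zeta=0.
\]
By Lemma~\ref{l:Z}, $v_1+irZ$ lies within $O(r^2)$ of the spectral subspace,
and $\sM$ annihilates these coordinates up to $O(r^2)$. The terms of order $r$
in the first row give
$\p_r\sM_{12}|_{r=0}=\kappa\chi\eps^2\omega_1+O(\eps^4)$. This determines the
coefficient of $\eps^2$ in the even analytic function $\sM_{12}/\xi_1$. Its
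coefficient of $r^2$ is given by \eqref{e:ST}.
\end{proof}

\subsection{The stability boundaries}

Write $\det(\lambda-\sM)=\lambda^3+a_2\lambda^2+a_1\lambda+a_0$. By the
Routh--Hurwitz criterion, all roots have negative real part if and only if
$a_2$, $a_0$ and $a_2a_1-a_0$ are positive. We use the abbreviations
\begin{gather*}
\mu=\omega_1^2,\qquad y=(1-\mu)\eps^2,\qquad P_1=1+P,\qquad \nu=P\kappa,\qquad
d=\tfrac{16}9-\tfrac83\kappa,\\
\Lambda=Y^2+\eps^2(\Sigma+y),\qquad \Lambda'=\eps^4+\eps^2r^2+r^2\Sigma.
\end{gather*}

\begin{lemma}\label{l:RH}
We have $a_2=\kappa\big(\eps^2+(8\mu+P_1)r^2\big)(1+o(1))$ and
\begin{align}
a_0&=\kappa r^2\big(\cG+o(1)\Lambda\big),\label{e:a0}\\
a_2a_1-a_0&=\kappa^3r^2\big(\cH_2\eps^4+\cH_1\eps^2r^2
+2(4\mu+P_1)^2r^2\Sigma+o(1)\Lambda'\big),\label{e:hur}
\end{align}
where
\begin{align*}
\cG&=\nu(Y^2+\eps^2\Sigma)-(2-d\mu)\,yY+2y(y+\gamma\mu\eps^2),\\
\cH_2&=4\mu+P_1-\tfrac23\kappa^{-2}(h-6+4\kappa)\,\mu(1-\mu),\\
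\cH_1&=(4\mu+P_1)(12\mu+P_1)\\
&\qquad+\kappa^{-2}(1-\mu)\Big[P_1\big(2-\tfrac83(1+\kappa)\mu\big)+24\mu
-\big(\tfrac{256}9+\tfrac{32}3\kappa\big)\mu^2\Big].
\end{align*}
\end{lemma}

\begin{proof}
Put $m_j=-\sM_{jj}$ and $D=m_1m_2-\sM_{12}\sM_{21}$. Then $a_2=m_1+m_2+m_3$ and
\begin{align*}
a_1&=D+m_3(m_1+m_2)-\sM_{23}\sM_{32}-\sM_{13}\sM_{31},\\
a_0&=m_3D-m_1\sM_{23}\sM_{32}-m_2\sM_{13}\sM_{31}
-\sM_{12}\sM_{23}\sM_{31}-\sM_{13}\sM_{32}\sM_{21}.
\end{align*}
Since $\eps^2r^2=\eps^2\xi_1^2+r^2y=o(1)(\Sigma+y)$, Lemma~\ref{l:matrix} and
\eqref{e:ST} give
\begin{gather*}
m_1=\kappa(\Sigma+\eps^2)(1+o(1)),\qquad m_2=\kappa\Sigma+o(1)(\Sigma+y),\\
m_1m_2=S^2+\kappa^2\eps^2\Sigma+o(1)\eps^2(\Sigma+y),\qquad
\sM_{12}\sM_{21}=T^2+o(1)\eps^2\Sigma.
\end{gather*}
This proves the formula for $a_2$ and shows that
$D=\kappa^2(Y^2+\eps^2\Sigma)+o(1)\Lambda$. The other products are
\begin{align*}
-\sM_{23}\sM_{32}&=r^2y\,(2-8\mu+o(1)),\\
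-\sM_{13}\sM_{31}&=r^2y\,(4\beta\mu+o(1)),\\
-\sM_{12}\sM_{23}\sM_{31}&=\kappa r^2y\,\big(4\chi\mu\eps^2-16\xi_1^2
+\tfrac{160}9\mu\xi_1^2+o(1)(\eps^2+\Sigma)\big),\\
-\sM_{13}\sM_{32}\sM_{21}&=o(1)\,r^2y\Sigma.
\end{align*}
Up to errors $o(1)\Sigma$, we have $2\Sigma-16\xi_1^2=-2Y$ and
$\mu\Sigma=4\mu\xi_1^2=\mu Y$. Since $4\beta-8+\frac{40}9=d$ and
$4\chi-6=2\gamma$, summation gives \eqref{e:a0}.

For $a_1$ we use instead $m_2=4\kappa\mu r^2+o(1)r^2$ and
$\sM_{12}\sM_{21}=O(\xi_1^2\eta^2)$. These give
$D=r^2(\eps^2+\Sigma)(4\kappa^2\mu+o(1))$, and hence
\begin{align*}
\frac{a_1}{\kappa^2r^2}
&=\Big(4\mu+P_1+\kappa^{-2}(1-\mu)\big(2-\tfrac83(1+\kappa)\mu\big)\Big)\eps^2
+(4\mu+2P_1)\Sigma+o(1)(\eps^2+\Sigma).
\end{align*}
Both $\Sigma$ and $Y$ equal $4\mu r^2+o(1)r^2$, and
$Y^2=(4\mu+o(1))r^2\Sigma$. As $\Lambda\le C\Lambda'$, \eqref{e:a0} becomes
\begin{align*}
\frac{a_0}{\kappa^3r^2}&=4P_1\mu r^2(\Sigma+\eps^2)
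-4\kappa^{-2}\mu(1-\mu)(2-d\mu)\eps^2r^2\\
&\qquad+2\kappa^{-2}(1-\mu)(1-\mu+\gamma\mu)\eps^4+o(1)\Lambda'.
\end{align*}
Now multiply $a_1$ by $a_2$, use $(\eps^2+r^2)(\eps^2+\Sigma)\le C\Lambda'$ and
$\eps^2\Sigma=(4\mu+o(1))\eps^2r^2$, and subtract $a_0$. This gives
\eqref{e:hur}.
\end{proof}

\begin{lemma}\label{l:signs}
If $P>P_*$ and $h>7$, then $\cG\ge c\Lambda$ and $\cH_1\ge P_1^2$. For every
$P>0$, the minimum of $\cH_2$ over $0\le\mu\le1$ has the sign of $h_*(P)-h$.
\end{lemma}

\begin{proof}
We have $\gamma>0$ and $d<2$, so the bound on $\cG$ is immediate when $Y\le0$.
When $Y>0$, write
\begin{equation}\label{e:G}
\cG=\big[\nu Y^2-(2-\nu)Yy+2y^2\big]+\nu\eps^2(\Sigma-Y)
+\mu Y(\nu\eps^2+dy)+2\gamma\mu\eps^2y.
\end{equation}
The bracket is at least $c(Y^2+y^2)$ on the quadrant $Y,y\ge0$ exactly when
$2-\nu<\sqrt{8\nu}$. This means $\nu>6-4\sqrt2$, that is, $P>P_*$. Next,
$\nu+d>0$: if $P\le2$ then $d\ge0$, and if $P\ge2$ then $\nu\ge\frac43$ and
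$d\ge-\frac89$. Thus $\nu\eps^2+dy\ge c\eps^2$. The bound follows from
\[
\Lambda=Y^2+Yy+y^2+\eps^2(\Sigma-Y)+\mu\eps^2Y+\mu\eps^2y.
\]

The quadratics $16\mu^2-19\mu+6$ and $40\mu^2-60\mu+24$ have negative
discriminant, so
\[
(1-\mu)\big[P_1(2-\tfrac{16}3\mu)+24\mu-40\mu^2\big]\ge-P_1\mu-4\mu^2.
\]
Since $\frac13\le\kappa\le1$, we get
$\cH_1\ge P_1^2+16P_1\mu+48\mu^2-9(P_1\mu+4\mu^2)\ge P_1^2$. The last assertion
follows from
\[
\min_{0<\mu<1}\frac{4\mu+P_1}{\mu(1-\mu)}
=\min_{0<\mu<1}\Big(\frac{P_1}\mu+\frac{P_1+4}{1-\mu}\Big)
=\big(\sqrt{P_1}+\sqrt{P_1+4}\,\big)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:onset}]
(i) At $r=0$ the eigenvalues of $\sM$ are $0$, $0$ and
$-\kappa\eps^2+O(\eps^4)$, which proves (D2). Condition (H) follows from
\eqref{e:chi}. By Lemmas~\ref{l:RH} and~\ref{l:signs} there is $r_1>0$ such
that, for $0<r\le r_1$ and all small $\eps$,
\[
a_2>0,\qquad a_0\ge cr^2\Lambda,\qquad
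cr^2\Lambda'\le a_2a_1-a_0\le Cr^2\Lambda'.
\]
With Proposition~\ref{p:mid}, this puts the spectrum of $L_\xi$ in the open
left half-plane for every $\xi\ne0$.

Now fix $\eps$ and allow constants to depend on it. By compactness and the
numerical range bound, it remains to prove (D1) as $r\to0$. In this limit two
roots $\lambda_1,\lambda_2$ tend to zero, and the third, $\lambda_3$, tends to
a negative number. We have
\[
a_0=-\lambda_1\lambda_2\lambda_3,\qquad
a_2a_1-a_0=-(\lambda_1+\lambda_2)(\lambda_1+\lambda_3)(\lambda_2+\lambda_3),
\]
and $\Lambda\ge c(\xi_1^2+\omega_2^2)\ge cr^2$. Therefore
$cr^2\le-(\lambda_1+\lambda_2)\le Cr^2$ and $\lambda_1\lambda_2\ge cr^4$.
Whether the two roots are real or conjugate, it follows that
$\Re\lambda_{1,2}\le-cr^2$.

(ii) If all roots have nonpositive real part, then $a_0\ge0$ and
$a_2a_1-a_0\ge0$. Suppose $h<7$. Fix $\mu<1$ with $1-\mu+\gamma\mu<0$ and take
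$r=\tau\eps$ with $\tau>0$ small and fixed. Then \eqref{e:a0} gives $a_0<0$ for
small $\eps$. If $h>h_*(P)$, fix $\mu$ with $\cH_2<0$. The same choice of $r$
makes \eqref{e:hur} negative. Finally, if $P<P_*$, choose $Y_0>0$ with
$\nu Y_0^2-(2-\nu)Y_0+2<0$, and take $4\xi_1^2=Y_0\eps^2$ with $\mu>0$ small
and fixed. Then $r=O(\eps)$, $\Lambda=O(\eps^4)$, and by \eqref{e:G}
\[
\lim_{\eps\to0}\eps^{-4}\cG=\nu Y_0^2-(2-\nu)Y_0+2+O(\mu)<0.
\]
Again $a_0<0$.
\end{proof}

\noindent{\bf Comparison with previous results.}
The values $h=7$ and $h=h_*(P)$ are the two skewed-varicose boundaries of
\cite{BB}. They are detected at $|\xi|\ll\eps$ and meet at $P=0.543\ldots$. The
threshold $P_*$ of \cite{ZS} is detected in the different regime
$|\xi_1|\sim\eps\ll|\xi_2|\ll\sqrt\eps$. Lemma~\ref{l:RH} covers both regimes,
and all the others, with a single error estimate.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

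Throughout this section $\bar U$ is a fixed roll, of any amplitude, satisfying
(D1), (D2) and (H).

\subsection{Spectral preparation}

By (D2) and compactness of the unit circle, there is $r_0\in(0,k/2)$ such that
for $|r|\le r_0$ the operator $L(r,\omega)$ has two eigenvalues near zero and
the rest of its spectrum in $\{\Re\lambda\le-c\}$. Let $\Pi$ be the
corresponding Riesz projector; it satisfies $\Pi=\Pi\PP=\PP\Pi$. Decreasing
$r_0$ if necessary, define $q_j$, $\ell_j$ and the $2\times2$ matrix $M$ by
\[
q_j=\Pi v_j,\qquad \Pi f=\ell_1(f)q_1+\ell_2(f)q_2,\qquad
Lq_j=M_{1j}q_1+M_{2j}q_2.
\]
These objects are smooth in $(r,\omega)$. By elliptic regularity this holds for
the $q_j$ in every Sobolev norm. As in \cite{BJNRZ,JZ}, we unfold the Jordan
block by setting
\[
\check M=\diag(r,1)\,M\,\diag(r,1)^{-1}.
\]

\begin{lemma}\label{l:prep}
For $0<r\le r_0$, uniformly in $\omega$, the following hold.
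\begin{itemize}
\item[(a)] $q_1=v_1+O(r)$ and $|\ell_2(f)-\ell(f)|\le Cr\|f\|_{L^2}$.
\item[(b)] $(1-\PP)\cA_\xi q_j=\nabla_\xi p_j$, with $p_1=\p_1\bar p+O(r)$ and
$p_2=O(1)$ in every Sobolev norm.
\item[(c)] $|\check M|\le Cr$ and $|e^{t\check M}|\le Ce^{-cr^2t}$ for $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $\ell\circ L(0,\omega)=0$, at $r=0$ the functional $\ell$ vanishes on
the range of $1-\Pi$. Also $\ell(v_1)=0$ and $\ell(v_2)=1$. Hence $\ell_2=\ell$
at $r=0$.

(b) On nonconstant modes take $p_j=\Delta_\xi^{-1}\dv_\xi\cA_\xi q_j$. On the
constant mode, \eqref{e:mom} allows us to take
$p_j=-\omega\cdot\cS(q_j)\omega$. Both expressions are smooth in $(r,\omega)$.
At $r=0$ we get $p_1=\p_1\bar p$, because $\cA v_1=\nabla\p_1\bar p$ and
$\cS(v_1)=0$.

(c) By \eqref{e:turn}, $M$ is even in $r$. Thus \eqref{e:chain} gives
$M_{12}=-\omega_2+O(r^2)$, and the other entries are $O(r^2)$. By
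Lemma~\ref{l:Z}, $(1-\Pi)(v_1+irZ)=O(r^2)$. At $r=0$ we have $\Pi Z=0$, since
$Z$ is even under $\cR$ and the $v_j$ are odd. Hence $q_1=v_1+irZ+O(r^2)$.
Applying $\ell$ to $Lq_1=M_{11}q_1+M_{21}q_2$ and using \eqref{e:mom}, we get
$M_{21}=r^2\omega_2\Gamma+O(r^3)$. Therefore
\[
\check M=r\omega_2\begin{pmatrix}0&-1\\ \Gamma&0\end{pmatrix}+O(r^2).
\]
By (H), conjugation by $\diag(\sqrt\Gamma,1)$ is uniformly bounded with bounded
inverse. It makes the leading term skew-symmetric, so the conjugated matrix has
Hermitian part $O(r^2)$. A unitary change of basis makes this matrix triangular
and preserves the size of its Hermitian part, so the off-diagonal entry is
$O(r^2)$. The diagonal entries have real part at most $-c_0r^2$ by (D1). Thus
$|e^{t\check M}|\le C(1+r^2t)e^{-c_0r^2t}$.
\end{proof}

\subsection{Linearized bounds}

A modulation of the roll produces, to first order, the divergence-free field
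\[
\cT\psi=\psi\,\p_1\bar U+(\p_1\psi)\,\bar u_3\e_3.
\]
We study the following problem for $\psi$, $V=(v,\vartheta)$ and a pressure
$\varpi$:
\begin{equation}\label{e:lin}
(\p_t-\cA)(V+\cT\psi)+\nabla(\varpi+\psi\,\p_1\bar p)=F,\qquad\dv v=0,\qquad
(\psi,V)|_{t=0}=(\psi_0,V_0).
\end{equation}
Since $\cA v_1=\nabla\p_1\bar p$, the equation involves only derivatives of
$\psi$.

A \emph{source} is a tuple $\bF=(F_0,\dots,F_4)$ in which $F_4$ has no
horizontal velocity components. It represents the right-hand side
\[
F=F_0+\p_1F_1+\p_2F_2+\p_zF_3+F_4,
\]
each term of which has the parities of $U$. Only $F_0$ can create horizontal
momentum. With $\nf(t)=\|F_0\|_{H^1}+\sum_{j\ge1}\|F_j\|_{H^2}$, put
\[
\|\bF\|_{\cY_0}=\|\nf\|_{L^2_t}+\|F_0\|_{L^{4/3}_tL^{4/3}},\qquad
\|\bF\|_{\cY_1}=\sup_{t\ge0}\,(1+t)^{3/2}
\big\|\nf+\|F_0\|_{L^1}\big\|_{L^2(t,t+1)}.
\]
These norms define Banach spaces $\cY_1\subset\cY_0$.

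A solution $\bV=(\psi,V,\varpi)$ will come with splittings
$\psi_t=\psi_t^I+\psi_t^{II}$, $V=V^I+V^{II}$ and
$\varpi=\varpi^I+\varpi^{II}$ into critical and damped parts. We measure it by
\begin{align*}
\na(t)&=\|(\nabla\psi,\psi_t^I,V^I,\varpi^I)\|_{H^4}+\|V^{II}\|_{H^2},\\
\nb(t)&=\|(\nabla\psi,\psi_t^I,V^I,\varpi^I)\|_{W^{3,4}}+\|V^{II}\|_{H^2},\\
\nc(t)&=\|(\nabla\psi_t,\psi_t^{II})\|_{H^2}+\|V^{II}\|_{H^3}
+\|(\p_tV,\nabla\varpi^{II})\|_{H^1},
\end{align*}
and
\begin{align*}
\|\bV\|_{\cX_0}&=\|\na\|_{L^\infty_t}+\|\nb\|_{L^4_t}+\|\nc\|_{L^2_t},\\
\|\bV\|_{\cX_1}&=\sup_{t\ge0}\Big[(1+t)^{1/2}\na(t)+(1+t)^{3/4}\nb(t)
+(1+t)\|\nc\|_{L^2(t,t+1)}\Big].
\end{align*}
In this subsection $\delta_0=\|V_0\|_{H^2}+\|\nabla\psi_0\|_{H^4}$ and
$\delta_1=\delta_0+\|\int_0^\pi v_{0,h}\,dz\|_{L^1}$, and $\dv v_0=0$.

\begin{proposition}\label{p:lin}
There is a linear map $(\psi_0,V_0,\bF)\mapsto\bV$ solving \eqref{e:lin} such
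that
\[
\|\bV\|_{\cX_0}\le C(\delta_0+\|\bF\|_{\cY_0}),\qquad
\lim_{t\to\infty}\na(t)=0.
\]
If $\psi_0=0$, then also, for all $t\ge0$,
\[
\|\bV\|_{\cX_1}+(1+t)^{1/2}\|\psi(t)\|_{L^\infty}
+(1+t)\|(\nabla\psi,V)(t)\|_{L^\infty}\le C(\delta_1+\|\bF\|_{\cY_1}).
\]
\end{proposition}

\begin{proof}
\emph{(i) A multiplier bound.} Suppose that $m(\xi;\cdot)$ is measurable in
$\xi$ and bounded in every Sobolev norm on the cell, and let
$f=\int_{r\le r_0}e^{i\xi\cdot x}m(\xi)w(\xi)\,d\xi$. Then for every $n$,
\begin{equation}\label{e:mult}
\|f\|_{H^n}\le C\|w\|_{L^2},\qquad
\|f\|_{W^{n,4}}\le C\|r^{1/2}w\|_{L^2},\qquad
\|f\|_{L^\infty}\le C\|w\|_{L^1}.
\end{equation}
To see this, expand $m$ in its Fourier series, which decays rapidly and
uniformly in $\xi$. Apply Plancherel's theorem and the embedding
$\dot H^{1/2}(\R^2)\subset L^4(\R^2)$ to each term.

\emph{(ii) Construction.} Assume first that $\psi_0\in H^5$; no constant will
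depend on $\|\psi_0\|_{L^2}$. Let $W$ solve $\p_tW=\PP\cA W+\PP F$ with
$W(0)=V_0+\cT\psi_0$. For $r\le r_0$ define
\[
\hat\psi^c=\ell_1(\check W),\qquad w=\big(r\hat\psi^c,\ \ell_2(\check W)\big),
\]
and set both equal to zero for $r>r_0$. Put
\[
W^I=\int_{r\le r_0}e^{i\xi\cdot x}\,\Pi\check W\,d\xi,\qquad W^{II}=W-W^I,
\qquad\psi_*=\psi_0-\psi^c(0).
\]
These functions are real, by conjugation symmetry. Splitting $\psi_0$ at
frequency $r_0$ and using $q_1=v_1+O(r)$, we see that
\[
W(0)=\int_{r\le r_0}e^{i\xi\cdot x}\hat\psi_0\,q_1\,d\xi+W_0,\qquad
\|W_0\|_{H^2}\le C\delta_0.
\]
Hence $\|w(0)\|_{L^2}+\|W^{II}(0)\|_{H^2}+\|\psi_*\|_{H^5}\le C\delta_0$. We
now define
\begin{gather*}
\psi=\psi^c+e^{-t}\psi_*,\qquad V^I=W^I-\cT\psi^c,\qquad
V^{II}=W^{II}-e^{-t}\cT\psi_*,\\
\varpi^I=\int_{r\le r_0}e^{i\xi\cdot x}
\Big(\frac{p_1-\p_1\bar p}r\,w_1+p_2w_2\Big)d\xi,\\
\nabla\varpi^{II}=(1-\PP)(\cA W^{II}+F)-e^{-t}\nabla(\psi_*\p_1\bar p).
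\end{gather*}
By Lemma~\ref{l:prep}(b), this solves \eqref{e:lin}. The critical amplitudes
satisfy
\begin{equation}\label{e:w}
\p_tw=\check Mw+g,\qquad g=\big(r\,\ell_1(\check F),\ \ell_2(\check F)\big).
\end{equation}
Let $\psi_t^I$ have Fourier transform $r^{-1}(\check Mw)_1$, and put
$\psi_t^{II}=\psi_t-\psi_t^I$.

By Lemma~\ref{l:prep}, each of $\nabla\psi^c$, $\psi_t^I$, $V^I$ and $\varpi^I$
has the form considered in (i). For $V^I$ the multiplier of $w_1$ is
$(q_1-v_1-i\xi_1\bar u_3\e_3)/r$; this is where subtracting the phase removes
the singularity. Also $|\p_tw|\le C(r|w|+\|\check F\|_{L^2})$. We conclude that
\begin{equation}\label{e:abc}
\begin{aligned}
\na&\le C\big(\|w\|_{L^2}+\|W^{II}\|_{H^2}+e^{-t}\delta_0\big),\\
\nb&\le C\big(\|w\|_{L^2}^{1/2}\|rw\|_{L^2}^{1/2}+\|W^{II}\|_{H^2}
+e^{-t}\delta_0\big),\\
\nc&\le C\big(\|rw\|_{L^2}+\|W^{II}\|_{H^3}+\nf+e^{-t}\delta_0\big).
\end{aligned}
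\end{equation}

\emph{(iii) The damped part.} The Bloch generators governing $W^{II}$ have
spectrum in a fixed half-plane $\{\Re\lambda\le-2c\}$. Their resolvents are
uniformly bounded on $\{\Re\lambda\ge-c\}$. This follows from sectoriality when
$|\lambda|+|\xi|$ is large, and otherwise from continuity in
$(\lambda,r,\omega)$ and compactness, applied separately for $r\le r_0$ and
$r\ge r_0$. The associated semigroup therefore decays exponentially in $L^2$.
In addition, the $H^2$ energy estimate gives
\[
\frac d{dt}\|W^{II}\|_{H^2}^2+c\|W^{II}\|_{H^3}^2
\le C\big(\|W^{II}\|_{L^2}^2+\nf^2\big).
\]
Combining the two facts and decreasing $c$, we obtain
\begin{equation}\label{e:damp}
\|W^{II}(t)\|_{H^2}^2+\int_0^te^{-c(t-s)}\|W^{II}(s)\|_{H^3}^2\,ds
\le Ce^{-ct}\delta_0^2+C\int_0^te^{-c(t-s)}\nf(s)^2\,ds.
\end{equation}
Thus $W^{II}$ is bounded in $L^\infty_tH^2\cap L^2_tH^3$, and hence in
$L^4_tH^2$, by $C(\delta_0+\|\bF\|_{\cY_0})$. For $\bF\in\cY_1$ the right side
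of \eqref{e:damp} is at most $C(\delta_0+\|\bF\|_{\cY_1})^2(1+t)^{-3}$.

\emph{(iv) The critical part.} The cell average of a Bloch transform is the
Fourier transform of the vertical average. So $\p_zF_3$ and $F_4$ do not
contribute to $\ell(\check F)$, while $\p_1F_1$ and $\p_2F_2$ contribute with a
factor $r$. By Lemma~\ref{l:prep}(a),
\begin{equation}\label{e:g}
|g|\le g_0+rg_1,\qquad g_0=|\ell(\check F_0)|,\qquad\|g_1\|_{L^2}\le C\nf.
\end{equation}
Moreover $\|g_0\|_{L^\infty}\le C\|F_0\|_{L^1}$, and the embedding
$L^{4/3}(\R^2)\subset\dot H^{-1/2}(\R^2)$ gives
$\|r^{-1/2}g_0\|_{L^2}\le C\|F_0\|_{L^{4/3}}$. By \eqref{e:w} and
Lemma~\ref{l:prep}(c) we have $|w|\le C\rho$, where
\[
\p_t\rho+cr^2\rho=g_0+rg_1,\qquad\rho(0)=|w(0)|.
\]
Multiplying by $\rho$ and integrating over $r\le r_0$, we find
\[
\frac12\frac d{dt}\|\rho\|_{L^2}^2+c\|r\rho\|_{L^2}^2
\le C\nf\,\|r\rho\|_{L^2}
+C\|F_0\|_{L^{4/3}}\|\rho\|_{L^2}^{1/2}\|r\rho\|_{L^2}^{1/2}.
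\]
H\"older's inequality in time now yields
\[
\|w\|_{L^\infty_tL^2}+\|rw\|_{L^2_tL^2}\le C(\delta_0+\|\bF\|_{\cY_0}).
\]
With \eqref{e:abc} and (iii), this is the $\cX_0$ bound. If $\bF$ vanishes for
large $t$, then $\na(t)\to0$ by dominated convergence and \eqref{e:damp}. Such
sources are dense in $\cY_0$, so the limit holds in general. Gradients of $H^5$
functions are dense among gradients in $H^4$. Both conclusions therefore extend
to general $\psi_0$, with $\psi(t)=\psi_0+\int_0^t\psi_t\,ds$.

\emph{(v) Decay rates.} If $\psi_0=0$, then $w(0)$ satisfies a bound of the
form \eqref{e:g}, with $\|g_0\|_{L^\infty}+\|g_1\|_{L^2}\le C\delta_1$. On the
disc $r\le r_0$ we have, for $n=0,1$,
\[
\|r^{n-1}e^{-cr^2t}\|_{L^1}+\|r^ne^{-cr^2t}\|_{L^2}
+\|r^{n+1}e^{-cr^2t}\|_{L^\infty}\le C(1+t)^{-(n+1)/2}.
\]
These two rates are preserved by convolution with $(1+t)^{-3/2}$. Summing
Duhamel's formula over unit time intervals, we get
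\[
\|r^nw(t)\|_{L^2}+\|r^{n-1}w(t)\|_{L^1}
\le C(\delta_1+\|\bF\|_{\cY_1})(1+t)^{-(n+1)/2},\qquad n=0,1.
\]
The remaining assertions follow from \eqref{e:mult}, \eqref{e:abc},
\eqref{e:damp} and $|\hat\psi^c|\le|w|/r$.
\end{proof}

\subsection{Nonlinear preparations}

If $\|\nabla\psi\|_{L^\infty}\le\frac12$, then $\Phi(t)$ is a diffeomorphism
with Jacobian $J=1-\p_1\psi$. Put
\[
\sC=J\,(D\Phi)^{-1}=\begin{pmatrix}1&\p_2\psi&0\\0&J&0\\0&0&J\end{pmatrix}.
\]
Its columns are divergence free. We define the perturbation variables by
\begin{equation}\label{e:piola}
\sC\,(u\circ\Phi)=\bar u+v,\qquad\theta\circ\Phi=\bar\theta+\vartheta,\qquad
p\circ\Phi=\bar p+\varpi.
\end{equation}
The first relation is the Piola transform, and it gives
$\dv v=J\,(\dv u)\circ\Phi$. The parities in $z$ are preserved as well.

\begin{lemma}\label{l:nonlin}
In the variables \eqref{e:piola}, system \eqref{e:B} takes the form
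\eqref{e:lin}, with $F$ represented by a source $\bN(\bV)$. We have $\bN(0)=0$.
For $j=0,1$ and $\bV,\bV'$ small in $\cX_j$,
\[
\|\bN(\bV)-\bN(\bV')\|_{\cY_j}
\le C\big(\|\bV\|_{\cX_j}+\|\bV'\|_{\cX_j}\big)\|\bV-\bV'\|_{\cX_j}.
\]
\end{lemma}

\begin{proof}
Let $U^\Phi=U\circ\Phi$ and $\p_3=\p_z$. Composing \eqref{e:B} with $\Phi$ and
multiplying by $J$, we obtain
\begin{multline}\label{e:cons}
\p_t(JU^\Phi)+\p_1(\psi_tU^\Phi)+\sum_{i=1}^3\p_i\big((\bar u_i+v_i)U^\Phi\big)
+\sC^{T}\nabla(\bar p+\varpi)\\
=\cD\dv\big(J^{-1}\sC\sC^T\nabla U^\Phi\big)+\cK(JU^\Phi).
\end{multline}
By \eqref{e:piola}, the first variations of $U$ and $p$ at $\bV=0$ are
$V+\cT\psi$ and $\varpi+\psi\,\p_1\bar p$. Since the roll solves \eqref{e:B},
the linear part of \eqref{e:cons} is the left side of \eqref{e:lin}.

The nonlinear part of $JU^\Phi$ is exactly $-Q$, where
$Q=(\nabla\psi\cdot v_h,\,0,\,0,\,\vartheta\,\p_1\psi)$. The nonlinear part of
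the pressure term is $(\sC-I)^T\nabla\varpi$. We set
\[
F_0=\p_tQ-(\sC-I)^T\nabla\varpi^{II},\qquad F_4=-\cK Q.
\]
The term $(\sC-I)^T\nabla\varpi^I$ is a divergence, because the columns of
$\sC-I$ are divergence free. We collect it in $F_1,F_2,F_3$, together with the
nonlinear parts of the fluxes in \eqref{e:cons}.

Each component of $F_1,\dots,F_4$ is a finite sum of terms
$a(x_1,z,\nabla\psi)\,f\,f'$. Here $a$ is smooth and periodic in $(x_1,z)$, the
factor $f$ is a component of $(\nabla\psi,V)$, and $f'$ is a component of
$(\nabla\psi,\nabla^2\psi,\psi_t,V,\nabla V,\varpi^I)$. Multiplication by $a$
is bounded on the algebra $H^2$. Split $f$ and $f'$ into parts $I$ and $II$,
counting spatial derivatives of $\psi$ as type $I$. A product of two factors of
type $I$ has $H^2$ norm at most $C\nb^2$, by H\"older's inequality. Next,
$\|f\,(f')^{II}\|_{H^2}\le C\na\nc$ and $\|f^{II}(f')^I\|_{H^2}\le C\nc\na$.

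The term $F_0$ is a sum of products of a component of $(\nabla\psi,V)$ with a
component of $(\nabla\psi_t,\p_tV,\nabla\varpi^{II})$. Altogether,
\[
\nf\le C(\nb^2+\na\nc),\qquad\|F_0\|_{L^{4/3}}\le C\nb\nc,\qquad
\|F_0\|_{L^1}\le C\na\nc.
\]
For $j=0$, H\"older's inequality places $\nb^2+\na\nc$ in $L^2_t$ and $\nb\nc$
in $L^{4/3}_t$. For $j=1$, both $\nb^2$ and $\na\nc$ are $O((1+t)^{-3/2})$ in
$L^2(t,t+1)$. Hence $\|\bN(\bV)\|_{\cY_j}\le C\|\bV\|_{\cX_j}^2$. The estimate
for differences follows by varying one factor at a time, since
$\|a(\cdot,\nabla\psi)-a(\cdot,\nabla\psi')\|_{H^2}
\le C\|\nabla\psi-\nabla\psi'\|_{H^2}$.
\end{proof}

\subsection{Nonlinear iteration}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Define $V_0$ from $(U_0,\psi_0)$ by \eqref{e:piola}. Then $\dv v_0=0$ and
$\|V_0\|_{H^2}\le C\delta_0$, and $V_0=U_0-\bar U$ when $\psi_0=0$. For a source
$\bF$, let $\bV[\bF]$ be the solution of Proposition~\ref{p:lin} with these
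data. By that proposition and Lemma~\ref{l:nonlin}, the map
$\bF\mapsto\bN(\bV[\bF])$ satisfies
\[
\|\bN(\bV[\bF])\|_{\cY_0}\le C(\delta_0+\|\bF\|_{\cY_0})^2
\]
on a small fixed ball of $\cY_0$. If $\delta_*$ is small, it has Lipschitz
constant at most $\frac12$ on that ball and preserves the ball of radius
$\delta_0$. Its fixed point gives a solution of \eqref{e:cons} with
$\|\bV\|_{\cX_0}\le C\delta_0$ and $\na(t)\to0$. In particular
$\|\nabla\psi\|_{L^\infty}\le\frac12$, so \eqref{e:piola} defines a global
solution of \eqref{e:B}. It takes the value $U_0$ at $t=0$ because
$\psi(0)=\psi_0$. Since $\|U\circ\Phi-\bar U\|_{H^2}\le C\na$, we obtain
\eqref{e:stab} and the convergence to zero.

If $\psi_0=0$ and $\delta_1\le\delta_*$, the same argument gives a fixed point
with $\|\bF\|_{\cY_1}\le\delta_1$. It agrees with the previous one because
$\cY_1\subset\cY_0$. We have $|U\circ\Phi-\bar U|\le C(|V|+|\nabla\psi|)$
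pointwise, so Proposition~\ref{p:lin} gives \eqref{e:rate1} for $q=2$ and
$q=\infty$. The other exponents follow by interpolation. Estimate
\eqref{e:rate2} follows from the bound on $\psi$ and
\[
\|U-\bar U\|_{L^\infty}\le\|U\circ\Phi-\bar U\|_{L^\infty}
+\|\p_1\bar U\|_{L^\infty}\|\psi\|_{L^\infty}.
\]

Finally, let $U+W$ be another solution with the same data, with
$W\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$. The energy identity gives
\[
\frac d{dt}\|W\|_{L^2}^2+c\|\nabla W\|_{L^2}^2
\le C\|W\|_{L^2}^2+C\|U\|_{L^\infty}\|W\|_{L^2}\|\nabla W\|_{L^2}.
\]
Since $U$ is bounded, Gr\"onwall's inequality shows that $W=0$.
\end{proof}

\end{document}
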